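\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sm}{\mathfrak{S}_m}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\SH}{\mathrm{SH}}
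\newcommand{\HH}{\mathrm{HH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\tde}{\tilde{\delta}}
\newcommand{\hA}{\hat{A}}
\newcommand{\sF}{\mathsf{F}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Fil}{Fil}

\title{The Fourier--Mukai partners of a generalized Kummer variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a projective hyperk\"ahler manifold $X$ of generalized Kummer type, we prove that every smooth projective variety derived equivalent to $X$ is again of generalized Kummer type. For this deformation type, in all dimensions, this settles the question whether derived equivalent hyperk\"ahler manifolds are deformation equivalent. We compose the equivalence with non-invertible Fourier transforms between generalized Kummer varieties. We then deform the resulting kernel, equivariantly for a finite Heisenberg group, to non-projective manifolds endowed with non-torsion gerbes. The support of the deformed kernel contains the graph of an isomorphism.
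\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The case of surfaces}

Two smooth complex projective varieties are Fourier--Mukai partners if their bounded derived categories of coherent sheaves are equivalent. Every partner of a K3 surface is a K3 surface (\textit{see} \cite[Chap.~10]{HuyFM}). Indeed, the derived category detects the triviality of the canonical bundle and the irregularity of a surface. Since K3 surfaces form a single deformation class, the partner is a deformation of the surface we started from. The last step is a classification theorem, and has nothing to do with derived categories.

\subsection{Higher dimensions: hyperk\"ahler manifolds}

A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold $X$ such that $\rH^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma_X$. Let $Y$ be a partner of a projective hyperk\"ahler manifold $X$. The following facts are known.
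\begin{itemize}
\item[--] The variety $Y$ is hyperk\"ahler, by Huybrechts and Nieper-Wi{\ss}kirchen \cite{HNW}.
\item[--] Taelman \cite{Tae} proved that $X$ and $Y$ have the same Looijenga--Lunts--Verbitsky Lie algebra and isomorphic rational Hodge structures. His proof rests on the Hochschild--Kostant--Rosenberg (HKR) isomorphism, corrected by the Duflo element $\sqrt{\td}$.
\item[--] The homological motives of $X$ and $Y$ are isomorphic, by recent work of Abuaf \cite{Abu}.
\end{itemize}
It is natural to ask whether $Y$ is a deformation of $X$. This question is recorded as open by Beckmann \cite[\S1.5]{Bec}. The known deformation types are distinguished by their dimension and their second Betti number, so the whole difficulty is to exclude a partner of \emph{unknown} type.

We consider the generalized Kummer varieties of Beauville \cite{Bea}. Throughout the paper, $n\geq 2$ and $m=n+1$. For an abelian surface $A$, we denote by $K_A$ the fibre over $0$ of the summation map $A^{[m]}\to A$. It is a hyperk\"ahler manifold of dimension $2n$ with $b_2=7$, and its hyperk\"ahler deformations are said to be of generalized Kummer type. Equivalences between such varieties have been constructed by Magni \cite{Mag} and by Donovan, Wang and Zhang \cite{DWZ}.

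The category $\Db(K_A)$ does have geometric models which are not of generalized Kummer type. For instance, it is the derived category of the orbifold $[K_{\hA}/\hA[m]]$, where $\hA$ is the dual surface (\S\ref{construction}). Related orbifolds appear in Kim's work on dual Lagrangian fibrations \cite{Kim}. We prove that no smooth variety of another deformation type occurs.

\subsection{The main result}

\begin{maintheorem}
Let $X$ be a projective hyperk\"ahler manifold of generalized Kummer type, and let $Y$ be a smooth complex projective variety such that $\Db(Y)\simeq\Db(X)$. Then $Y$ is a hyperk\"ahler manifold deformation equivalent to $X$.
\end{maintheorem}

In particular $Y$ is diffeomorphic to $X$, and has the same Chern numbers, Beauville--Bogomolov lattice and Fujiki constant.

Let us describe the proof. An equivalence sends the class of a point of $Y$ to a multiple of the $n$-th power of an isotropic vector $w$, which lives in a quadratic space of dimension $9$ attached to $X$. Suppose that $w$ corresponds to the class of a point of $X$. Then the kernel extends to very general deformations of $X$ and $Y$ carrying very general gerbes. There, its support is a finite correspondence, and simple connectedness produces an isomorphism.

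This argument does not require the kernel to be invertible. We can therefore move $w$ by means of a Fourier transform $\Db(K_A)\to\Db(K_{\hA})$ that is not an equivalence. The only obstruction that remains is an integer $d$ such that $d^2$ divides $m$. To prove that $d=1$, we play two divisibility properties against each other. The first one comes from a Heisenberg group acting on the fibres of a Lagrangian fibration. The second one comes from the invariance of the class of $\cO_Y$ under the translations of $K_A$.

Several ideas used here come from earlier work. Deforming a kernel to a generic non-projective manifold is the method of Huybrechts, Macr\`i and Stellari \cite{HMS} for K3 surfaces. Our deformation statement is an analytic version of the semiregularity theorem of Buchweitz and Flenner \cite{BF1}; \textit{see} \cite{Pri,Per} for twisted and equivariant algebraic versions, and \cite{BLM} for the Chern--Simons approach. The lattice of \S\ref{lattice} is modelled on the one introduced for Hilbert schemes by Taelman \cite{Tae} and Beckmann \cite{Bec}.

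\subsection{Plan of the paper}
\begin{itemize}
\item[--] \S2 recalls how kernels act on the cohomology of hyperk\"ahler manifolds.
\item[--] In \S3 we deform kernels along gerbes and study their supports. The analytic part of the argument is postponed to Appendix~\ref{appendix}.
\item[--] \S4 introduces the Fourier transform of $K_A$ and the finite groups acting on its iterates.
\item[--] \S5 contains the proof of the theorem, and \S6 says what remains open.
\end{itemize}

\section{Generalities on the cohomological action of kernels}

\subsection{The extended Mukai space}

We refer to \cite{LL,Ver1}, \cite[\S3]{Tae} and \cite[\S2]{Bec} for this material. Let $X$ be a hyperk\"ahler manifold of dimension $2n$, with Beauville--Bogomolov form $q$. We write $q(x)=q(x,x)$, and we normalize the Fujiki constant by $\int_X\lambda^{2n}=c_X\frac{(2n)!}{2^n n!}\,q(\lambda)^n$. Put
\[
\tH(X)=\Q\alpha\oplus\rH^2(X,\Q)\oplus\Q\beta ,
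\]
where $\alpha$ and $\beta$ are isotropic, orthogonal to $\rH^2(X,\Q)$, and $q(\alpha,\beta)=-1$. The Lie algebra $\g(X)$ generated by the Lefschetz $\mathfrak{sl}_2$-triples on $\rH^*(X,\Q)$ is $\mathfrak{so}(\tH(X))$. For $\lambda\in\rH^2(X,\Q)$, multiplication by $e^\lambda$ corresponds to the isometry
\[
e^\lambda\colon\quad \alpha\mapsto\alpha+\lambda+\tfrac12 q(\lambda)\beta,\qquad x\mapsto x+q(\lambda,x)\beta\quad(x\in\rH^2),\qquad \beta\mapsto\beta .
\]

The subalgebra $\SH(X)$ generated by $\rH^2(X,\Q)$ is an absolutely irreducible $\g(X)$-module, which has multiplicity one in $\rH^*(X,\Q)$. We identify it with the harmonic part of $\mathrm{Sym}^n\tH(X)$ by sending $1$ to $\alpha^n/n!$. Thus each isotropic vector $u$ defines a cohomology class $u^n$, and
\begin{equation}\label{powers}
(e^\lambda\alpha)^n=n!\,e^\lambda,\qquad \beta^n=c_X\,\pt,\qquad \langle u^n,u'^n\rangle=c_X\,n!\,\bigl(-q(u,u')\bigr)^n .
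\end{equation}
Here $\langle\,,\rangle$ is the Mukai pairing, so that $\chi(E,E')=\langle v(E),v(E')\rangle$ with $v(E)=\ch(E)\sqrt{\td_X}$. If $u$ lies in $\rH^2$, then $u^n$ is the usual cup power.

Nieper-Wi{\ss}kirchen's formula \cite{Nie} says that $\int_X\sqrt{\td_X}\,e^\lambda$ is a constant multiple of $(2r_X+q(\lambda))^n$ for some $r_X\in\Q$. Equivalently (\textit{see} \cite[\S3]{Bec}),
\begin{equation}\label{todd}
\langle\sqrt{\td_X},u^n\rangle=c_X\bigl(-q(\alpha+r_X\beta,u)\bigr)^n\qquad\text{for all isotropic } u .
\end{equation}

\subsection{Admissible kernels}

Let $X$ and $Y$ be projective hyperk\"ahler manifolds of dimension $2n$. A kernel $\cQ\in\Db(Y\times X)$ defines a functor $\Db(Y)\to\Db(X)$, which we denote by the same letter. The class $v(\cQ)$ defines a map $\cQ^{\rH}\colon\rH^*(Y,\Q)\to\rH^*(X,\Q)$.

\begin{definition}
The kernel $\cQ$ is \emph{admissible} if $\cQ^{\rH}$ is nonzero on $\SH(Y)$, and if there is a similitude $\varphi\colon\tH(Y)\to\tH(X)$ such that $\cQ^{\rH}\circ x=(\varphi x\varphi^{-1})\circ\cQ^{\rH}$ for all $x\in\g(Y)$.
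\end{definition}

In this case $\cQ^{\rH}$ maps $\SH(Y)$ isomorphically onto $\SH(X)$. By Schur's lemma, $\varphi$ is unique up to a scalar, and $\cQ^{\rH}(u^n)=\mu\,(\varphi u)^n$ for a constant $\mu\in\Q^\times$. The operator equal to $i-j$ on $\rH^{i,j}$ belongs to $\g\otimes\C$ and commutes with $\cQ^{\rH}$, so $\varphi(\sigma_Y)\in\C\sigma_X$. Admissible kernels are stable under composition.

\begin{lemma}\label{taelman}
Assume that $b_2(X)=7$, and let $\Phi\colon\Db(Y)\to\Db(X)$ be an equivalence. Then $b_2(Y)=7$ and $\Phi$ is admissible.
\end{lemma}

\begin{proof}
By \cite[Thm.~A]{Tae}, $\Phi^{\rH}$ conjugates $\g(Y)$ onto $\g(X)$, whence $b_2(Y)=7$. The Lie algebra $\mathfrak{so}_9(\C)$ has a unique irreducible representation of dimension $9$, and its invariant quadratic form is unique up to a scalar. Hence any isomorphism $\g(Y)\simeq\g(X)$ is induced by a rational similitude.
\end{proof}

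\subsection{Twisted Hodge filtrations}\label{filtrations}

Let $l\subset\tH(X)_\C$ be an isotropic line. Choose an isotropic line $l'$ not orthogonal to $l$, and let $h\in\g(X)_\C$ act by $2$ on $l$, by $-2$ on $l'$, and by $0$ on $(l+l')^\perp$. We denote by $\Fil^k_l$ the sum of the eigenspaces of $h$ in $\rH^*(X,\C)$ with eigenvalue at least $k$. Two choices of $h$ are conjugate under the exponential of an element of positive $h$-weight, so $\Fil_l$ depends only on $l$. We record two consequences of the definition.
\begin{itemize}
\item[--] If $X_t$ is a small deformation of $X$ with period $\sigma_t$ and if $B\in\rH^2(X,\C)$, then
\[
\Fil^k_{\C e^B\sigma_t}=e^B\cdot\bigoplus_{i-j\geq k}\rH^{i,j}(X_t).
\]
\item[--] If $\cQ$ is admissible, then $\cQ^{\rH}(\Fil^k_l)\subset\Fil^k_{\varphi(l)}$ for every isotropic line $l\subset\tH(Y)_\C$.
\end{itemize}

\section{Deformations of kernels along gerbes}

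\subsection{Complexes twisted by a two-form}

\subsubsection{Setting}
Let $Z$ be a compact complex manifold and let $B$ be a closed complex $2$-form on $Z$. We use Block's cohesive modules \cite{Blo}.

\begin{definition}
A \emph{$B$-complex} is a $\Z$-graded smooth complex vector bundle $E$ of finite total rank, with an operator $D$ of total degree one on $A^{0,*}(Z,E)$ that satisfies the Leibniz rule with respect to $\bar\partial$ and the equation $D^2=-2\pi i\,B^{0,2}$.
\end{definition}

The component of $D$ of form degree zero makes $E$ a complex of smooth bundles. The \emph{support} $S$ of $E$ is the set of points where this complex is not exact. Thus $E$ has a class in the topological K-group $\mathrm{K}(Z,Z\smallsetminus S)$. One can pull back $E$ by a holomorphic map, and the support of the pullback is the preimage of $S$.

Locally we can write $B^{0,2}=\bar\partial c$, so that $D+2\pi i\,c$ has square zero. The resulting module is locally homotopy equivalent to the Dolbeault complex of a bounded complex of holomorphic bundles (\cite[\S4]{Blo}, \cite[Chap.~5]{BSW}). Hence $S$ is an analytic subset. Moreover, the local cohomology sheaves glue to coherent sheaves twisted by the image of $\pm[B^{0,2}]$ under the exponential map $\rH^2(Z,\cO_Z)\to\rH^2(Z,\cO_Z^\times)$. For $B=0$, the homotopy category of $B$-complexes is $\Db_{\mathrm{coh}}(Z)$ (\textit{loc.\ cit.} and \cite[Chap.~6]{BSW}).

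For two $B$-complexes $E$ and $E'$, the space $A^{0,*}(Z,\Hom(E,E'))$ is an elliptic complex, whose cohomology we denote by $\Ext^*(E,E')$. The dimensions of these groups are upper semicontinuous when the complex structure and the operators vary. The same holds for their invariant parts if a finite group acts.

\subsubsection{Supports}

\begin{lemma}\label{connected}
Let a finite group $H$ act on $(Z,B)$ and on a $B$-complex $E$. If $\dim\Ext^0(E,E)^H\leq1$, the support of $E$ is not the disjoint union of two nonempty closed $H$-invariant subsets.
\end{lemma}

\begin{proof}
The complex of fine sheaves $\mathcal{A}^{0,*}(\End E)$ is exact outside the support. A decomposition of the support would therefore split $\Ext^0(E,E)$ into two $H$-stable summands. Both components of the identity would be invariant. They would also be nonzero, as one sees by restricting to a point of each subset.
\end{proof}

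\begin{lemma}\label{isotropic}
Let $X$ be a hyperk\"ahler manifold with symplectic form $\sigma$. There is a countable set $\Sigma\subset\C$ with the following property. Assume that $[B]^{0,2}=s\bar\sigma$ with $s\notin\Sigma$, and let $S$ be the support of a $B$-complex on $X$.
\begin{enumerate}
\item[(i)] If $\NS(X)=0$, then $S$ is finite.
\item[(ii)] If $\NS(X)$ has rank one and $\pi\colon X\to\PP^n$ is a Lagrangian fibration, then $\pi(S)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\omega$. Let $\Sigma$ be the field generated by the numbers $\int_X\eta\,\sigma^a\bar\sigma^b\omega^c$, where $\eta\in\rH^*(X,\Q)$ and $a,b,c\geq0$. Let $j\colon W\to X$ be a resolution of an irreducible component of $S$, of dimension $k$. The pullback of our complex has support $W$, so one of its twisted cohomology sheaves has positive rank $r$. The double dual of the $r$-th exterior power of this sheaf is a line bundle twisted by the $r$-th power of the gerbe, and this power is therefore trivial. By the exponential sequence, $s\,j^*\bar\sigma$ is the image in $\rH^2(W,\cO_W)$ of a class $\gamma\in\rH^2(W,\Q)$.

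If $j^*\sigma\neq0$, then $k\geq2$, and pairing with $j^*(\sigma\omega^{k-2})$ gives
\[
s\int_X j_*(1)\,\sigma\bar\sigma\,\omega^{k-2}=\int_X j_*(\gamma)\,\sigma\,\omega^{k-2}.
\]
The integral on the left is positive, so $s\in\Sigma$, which is excluded. Hence $j^*\sigma=0$. The orthogonal complement of the kernel of $j^*$ on $\rH^2(X,\Q)$ then consists of Hodge classes, so this kernel contains $\NS(X)^\perp$.

In case (i) we get $j^*[\omega]=0$, so $W$ is a point. In case (ii), $\NS(X)_\Q$ is spanned by the isotropic class $c_1(\pi^*\cO(1))$. This class belongs to $\NS(X)^\perp$, so $\pi\circ j$ is constant.
\end{proof}

\subsection{The deformation theorem}

\subsubsection{Semiregularity}
The semiregularity map \cite{BF1} of a perfect complex $\cQ$ on $Z$, with Atiyah class $\mathrm{at}_\cQ$, is
\[
\mathrm{sr}\colon\Ext^2(\cQ,\cQ)\longrightarrow\bigoplus_i\rH^{i+2}(Z,\Omega^i_Z),\qquad o\longmapsto\mathrm{tr}\bigl(o\circ\exp(\mathrm{at}_\cQ)\bigr).
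\]
The following statement is proved in Appendix~\ref{appendix}.

\begin{theorem}\label{semireg}
Let a finite group $H$ act on a compact K\"ahler manifold $Z$. Let $\cQ$ be a bounded complex of $H$-equivariant holomorphic vector bundles such that $\mathrm{sr}$ is injective on $\Ext^2(\cQ,\cQ)^H$. Let $(Z_t,B_t)$ be a smooth family of $H$-invariant complex structures and $H$-invariant closed $2$-forms, with $(Z_0,B_0)=(Z,0)$. For every sufficiently small $t$ such that
\begin{equation}\label{hodge}
\ch(\cQ)\,e^{-B_t}\in\bigoplus_{i\geq j}\rH^{i,j}(Z_t),
\end{equation}
the graded smooth bundle underlying $\cQ$ carries an $H$-invariant structure $D_t$ of $B_t$-complex on $Z_t$. As $t\to0$, the operator $D_t$ tends to the Dolbeault operator of $\cQ$ in the $C^\infty$ topology.
\end{theorem}

\subsubsection{Good kernels}
Let $X$ and $Y$ be projective hyperk\"ahler manifolds of dimension $2n$.

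\begin{definition}
A \emph{good kernel} is an admissible kernel $\cQ\in\Db(Y\times X)$, endowed with an equivariant structure for a finite group $H$, such that:
\begin{itemize}
\item[--] $H$ acts trivially on $Y$, and acts on $X$ (not necessarily faithfully) by automorphisms inducing the identity on $\rH^2(X,\Z)$;
\item[--] the functor $\Db(Y)\to\Db_H(X)$ defined by $\cQ$ is fully faithful.
\end{itemize}
\end{definition}

When $b_2=7$, an equivalence is a good kernel for the trivial group.

\begin{lemma}\label{goodsr}
If $\cQ$ is a good kernel, then $\mathrm{sr}$ is injective on $\Ext^2(\cQ,\cQ)^H$.
\end{lemma}

\begin{proof}
Put $Z=Y\times X$. By full faithfulness and adjunction, $\HH^*(Y)\to\Ext^*(\cQ,\cQ)^H$ is bijective. This map factors through the natural map $\HH^*(Z)\to\Ext^*(\cQ,\cQ)$. Via the HKR isomorphism, the latter sends $\xi\in\rH^*(Z,\Lambda^*\mathrm{T}_Z)$ to $\xi\lrcorner\exp(\mathrm{at}_\cQ)$ (\cite[Thm.~4.5]{Cal}, \cite{BF2}).

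Let $o$ be a nonzero invariant class of degree two. The holomorphic volume form of $Z$ is invariant. Hence Serre duality provides an invariant class $o'$ of degree $4n-2$ with $\mathrm{tr}(o\circ o')\neq0$. Write $o'=\xi\lrcorner\exp(\mathrm{at}_\cQ)$. Then $\mathrm{tr}(o\circ o')$ is a signed sum of contractions of the components of $\xi$ with those of $\mathrm{sr}(o)$. Therefore $\mathrm{sr}(o)\neq0$.
\end{proof}

Let $\cQ$ be a good kernel with similitude $\varphi$. Let $\Omega$ be a small neighbourhood of $\C\sigma_X$ in the set of isotropic lines of $\tH(X)_\C$ that are orthogonal to $\beta_X$ and to $\varphi(\beta_Y)$. A line $t\in\Omega$ is spanned by a vector $\sigma_t+s\beta_X$ with $\sigma_t\in\rH^2(X,\C)$. By the local Torelli theorem, $\sigma_t$ is the period of a small deformation $X_t$ of $X$. We can write $\sigma_t+s\beta_X=e^{B_{X,t}}\sigma_t$, where $B_{X,t}$ is a small multiple of the closed form $\bar\sigma_X$. In the same way, the line $\varphi^{-1}(t)$ determines a deformation $Y_t$ and a form $B_{Y,t}$. We put $B_t=B_{X,t}-B_{Y,t}$. Note that $B_t=0$ if $t$ is also orthogonal to $\alpha_X$ and to $\varphi(\alpha_Y)$.

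\begin{proposition}\label{deform}
After shrinking $\Omega$, the kernel $\cQ$ deforms to an $H$-equivariant $B_t$-complex $\cQ_t$ on $Y_t\times X_t$ for all $t\in\Omega$. The support of $\cQ_t$ surjects onto both factors. The restriction $\cQ_{t,y}$ to $\{y\}\times X_t$ satisfies $\dim\Ext^0(\cQ_{t,y},\cQ_{t,y})^H\leq1$ for all $y$.
\end{proposition}

\begin{proof}
Represent $\cQ$ by a bounded complex of equivariant vector bundles. The group $H$ acts trivially on $\rH^1(X,\mathrm{T}_X)$, so Kuranishi's construction with an invariant metric gives $H$-invariant complex structures $X_t$. By \S\ref{filtrations}, the map $e^{-B_{X,t}}\circ\cQ^{\rH}\circ e^{B_{Y,t}}$ does not decrease the difference $i-j$ of the Hodge indices. The Todd classes have pure type $(i,i)$ in each degree, so this is condition \eqref{hodge}. We can thus apply Lemma~\ref{goodsr} and Theorem~\ref{semireg}.

The image of $\cQ^{\rH}$ contains $1$, and $\cQ^{\rH}(\pt)\neq0$. Hence the restrictions of $\ch(\cQ)$ to $Y\times\{x\}$ and to $\{y\}\times X$ are nonzero, and the support meets all these slices. The last assertion holds for $\cQ$ by full faithfulness. It persists by semicontinuity and compactness of $Y$.
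\end{proof}

\subsection{Two applications}

\subsubsection{Projective deformations of an equivalence}

\begin{proposition}\label{special}
Assume that $b_2(X)=7$ and that $\cQ$ is an equivalence. Let $t\in\Omega$ be close enough to $\C\sigma_X$. If $B_t=0$ and $X_t$ has maximal Picard number, then $X_t$ and $Y_t$ are projective, and there is an equivalence $\Db(Y_t)\to\Db(X_t)$ acting on cohomology as $\cQ^{\rH}$.
\end{proposition}

\begin{proof}
The plane spanned by the real and imaginary parts of the period is rational for $X_t$, hence for $Y_t$. Both manifolds are thus projective by Huybrechts' criterion \cite{HuyBasic}. By Block's equivalence and GAGA, $\cQ_t$ is homotopy equivalent to a bounded complex of algebraic vector bundles. A homotopy equivalence induces one of the underlying complexes of smooth bundles, so the Chern character is still $\ch(\cQ)$. Let $\Phi_t$ be the associated functor, and $\Phi_t^R$ its right adjoint.

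Fix a metric on $Y$. Choose $\varepsilon>0$ such that each ball of radius $\varepsilon$ carries a function that is strictly plurisubharmonic for all nearby complex structures. By semicontinuity and compactness, for $t$ close enough to $\C\sigma_X$ we have $\Ext^i(\cQ_{t,y'},\cQ_{t,y})=0$ as soon as $i\notin[0,2n]$ or $\mathrm{dist}(y,y')\geq\varepsilon$. These groups are $\Ext^i(\cO_{y'},C_y)$, where $C_y=\Phi^R_t\Phi_t(\cO_y)$. The support of $C_y$ is thus a compact analytic subset of a ball, so it is finite.

If $a\leq b$ are the extreme degrees of the cohomology of $C_y$ at a point $y'$, then $\Ext^a(\cO_{y'},C_y)$ and $\Ext^{b+2n}(\cO_{y'},C_y)$ are nonzero. Hence $C_y$ is a sheaf. Its length is $\chi(\Phi_t\cO_{Y_t},\Phi_t\cO_y)$, which is $1$ by Riemann--Roch. As $\Hom(\cO_y,C_y)\neq0$, we get $C_y=\cO_y$. By the Bondal--Orlov criterion, $\Phi_t$ is fully faithful. It is an equivalence because the canonical bundles are trivial \cite[Chap.~7]{HuyFM}.
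\end{proof}

\subsubsection{Kernels preserving the class of a point}

\begin{proposition}\label{graph}
Let $\cQ$ be a good kernel such that $\varphi(\beta_Y)\in\Q\beta_X$. Then $X$ and $Y$ are deformation equivalent. If moreover $H$ is trivial and $\cQ^{\rH}(1)=1$, then $\cQ^{\rH}(\sqrt{\td_Y})=\sqrt{\td_X}$.
\end{proposition}

\begin{proof}
Here $\Omega$ consists of all lines $\C(\sigma_t+s\beta_X)$ near $\C\sigma_X$. Choose $\sigma_t$ such that $\NS(X_t)=0$. The similitude $\varphi$ induces a rational Hodge similitude between the spaces $\beta^\perp/\beta=\rH^2$. Hence $Y_t$ is independent of $s$, and $\NS(Y_t)=0$. The classes $[B_{X,t}]^{0,2}$ and $[B_{Y,t}]^{0,2}$ are nonconstant affine functions of $s$. By Lemma~\ref{isotropic}~(i), applied to the slices, for $s$ outside a countable set the support $S$ of $\cQ_t$ is finite over both factors. It therefore has an irreducible component $W$ which is finite and surjective over both factors.

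The manifold $X_t$ contains no divisor. Hence $W\to X_t$ is an unramified covering outside an analytic subset of $X_t$ of codimension at least two. The complement of this subset is simply connected, so the covering has degree one. As $X_t$ is normal, $W\to X_t$ is an isomorphism. The same holds for $W\to Y_t$. Thus $W$ is the graph of an isomorphism $g\colon Y_t\to X_t$.

If $H$ is trivial, the fibres of $S\to Y_t$ are single points by Lemma~\ref{connected}, so $S=W$. By the Thom isomorphism, the topological K-class of $\cQ$ is the direct image of a class $\xi\in\mathrm{K}(W)=\mathrm{K}(Y)$. The Riemann--Roch formula for the embedding of $W$ gives $\cQ^{\rH}(x)=g_*(\ch(\xi)\,x)$. If $\cQ^{\rH}(1)=1$, then $\ch(\xi)=1$. So $\cQ^{\rH}=g_*$, and this map preserves Chern classes.
\end{proof}

\begin{corollary}\label{invariant}
Assume that $b_2(X)=7$, and let $\Phi\colon\Db(Y)\to\Db(X)$ be an equivalence. The class $v(\Phi\cO_Y)$ is fixed by every automorphism $\tau$ of $X$ that acts trivially on $\rH^2(X,\Z)$.
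\end{corollary}

\begin{proof}
The autoequivalence $\Phi^{-1}\tau_*\Phi$ acts trivially on $\SH(Y)$, so it fixes $1$ and $\pt$. By Proposition~\ref{graph}, it fixes $v(\cO_Y)$.
\end{proof}

\section{The Fourier transform of a generalized Kummer variety}

\subsection{Construction}\label{construction}

Let $A$ be an abelian surface. Recall \cite{Bea} that $c_{K_A}=m$, and that
\[
\rH^2(K_A,\Z)=\rH^2(A,\Z)\oplus\Z\delta,\qquad q(\delta)=-2m .
\]
This sum is orthogonal, and $2\delta$ is the class of the divisor of non-reduced subschemes. The group $\Gamma_A=A[m]$ acts on $K_A$ by translations, and trivially on $\rH^2$. The line bundle $\cO(-\delta)$ is the determinant of the tautological bundle $\cO^{[m]}$, so it is $\Gamma_A$-linearized.

Let $N_A$ be the kernel of the sum $A^m\to A$, and let $I\subset K_A\times N_A$ be the isospectral variety. The projection $\mathrm{pr}_K\colon I\to K_A$ is finite and flat of degree $m!$, and
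\[
\Psi_A=(\mathrm{pr}_{K*}\,\mathbb{L}\mathrm{pr}_N^*\,-)^{\Sm}\colon\ \Db_{\Sm}(N_A)\longrightarrow\Db(K_A)
\]
is an equivalence. Indeed, it is the transpose of the McKay equivalence of \cite{BKR,Hai} (\textit{see} \cite[\S6]{Mea} for Kummer varieties). Its kernel is $\Gamma_A$-equivariant.

For $\lambda\in\NS(A)_\Q$, let $\lambda^\boxtimes$ be the restriction to $N_A$ of the sum of the $m$ pullbacks of $\lambda$ to $A^m$. We call \emph{slope} the quotient of $c_1$ by the rank. The map $\mathrm{pr}_K$ is a Galois covering, ramified with index two over the divisor of class $2\delta$. Hence $\mathrm{pr}_{K*}\cO_I$ has slope $-\delta/2$. Writing $\Ind$ for induction from the trivial subgroup, we get:
\begin{equation}\label{slope}
\text{if $G$ has rank $r\neq0$ and slope $\lambda^\boxtimes$, then $\Psi_A(\Ind G)$ has rank $m!\,r$ and slope $\lambda-\tfrac{\delta}{2}$.}
\end{equation}

The dual abelian variety of $N_A$ is $\hA^m/\hA$. The natural map $\iota\colon N_{\hA}\to\hA^m/\hA$ is an isogeny with kernel $\Gamma_{\hA}$. Mukai's equivalence \cite{Muk} is $\Sm$-equivariant. Combining it with the McKay equivalences, as in \cite{Plo}, we obtain an equivalence
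\[
\widetilde{\sF}_A\colon\ \Db(K_A)\simeq\Db_{\Sm}(N_A)\simeq\Db_{\Sm\times\Gamma_{\hA}}(N_{\hA})\simeq\Db_{\Gamma_{\hA}}(K_{\hA}).
\]

\begin{definition}
The \emph{Fourier transform} $\sF_A\colon\Db(K_A)\to\Db(K_{\hA})$ is the composition of $\widetilde{\sF}_A$ with the forgetful functor. We denote its kernel by $\cF_A$.
\end{definition}

Let $\cP$ be the pullback to $N_A\times N_{\hA}$ of the Poincar\'e bundle of $N_A$. It is also the pullback of the Poincar\'e bundle of $N_{\hA}$ by the dual isogeny $\hat\iota$, whose kernel is $\Gamma_A$. So both $\Gamma_A$ and $\Gamma_{\hA}$ act on $\cP$, and they commute with $\Sm$. The commutator of these two actions is the perfect pairing between $\ker\hat\iota$ and $\ker\iota$. Therefore $\cF_A$ is equivariant for the Heisenberg group
\[
1\longrightarrow\mu_m\longrightarrow\mathcal{H}_A\longrightarrow\Gamma_A\times\Gamma_{\hA}\longrightarrow1
\]
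of this pairing, with $\mu_m$ acting by scalars. In particular, $\widetilde{\sF}_A$ turns the translations by $\Gamma_A$ into the twists by the characters of $\Gamma_{\hA}$. If $\sF_A^R$ denotes the right adjoint of $\sF_A$, it follows that
\begin{equation}\label{adjoint}
\sF_A^R\,\sF_A\simeq\bigoplus_{\tau\in\Gamma_A}\tau_*,\qquad \sF_A\,\sF_A^R\simeq\bigoplus_{\tau\in\Gamma_{\hA}}\tau_* .
\end{equation}

\subsection{Action on cohomology}\label{lattice}

\begin{lemma}
The kernel $\cF_A$ is admissible.
\end{lemma}

\begin{proof}
We adapt the argument of \cite[\S2]{Tae}. As $\widetilde{\sF}_A$ is an equivalence, the map $\HH^2(K_A)\to\Ext^2(\cF_A,\cF_A)^{\Gamma_{\hA}}$ is bijective. The group $\Gamma_{\hA}$ acts trivially on $\HH^2(K_{\hA})$. So each $\xi\in\HH^2(K_{\hA})$ acts on $\cF_A$ in the same way as a unique element $\theta(\xi)\in\HH^2(K_A)$. Identify cohomology with Hochschild homology by the corrected HKR isomorphism. Then $\sF_A^{\rH}\circ\theta(\xi)=\xi\circ\sF_A^{\rH}$, by \cite[Prop.~6.1]{AT}. By \eqref{adjoint}, the image of $\sF_A^{\rH}$ contains $\SH(K_{\hA})$, hence the holomorphic volume form. No nonzero $\xi$ annihilates this form, so $\theta$ is injective. It is bijective because the dimensions agree.

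The map $\sF_A^{\rH}$ respects the Hochschild grading. For general $\xi$, both $\xi$ and $\theta(\xi)$ have the hard Lefschetz property for this grading, so $\sF_A^{\rH}$ intertwines the corresponding $\mathfrak{sl}_2$-triples. By \cite[\S2]{Tae}, such triples generate $\g\otimes\C$. Hence the rational Lie algebra of pairs $(x,x')\in\g(K_A)\oplus\g(K_{\hA})$ such that $\sF^{\rH}_Ax=x'\sF^{\rH}_A$ surjects onto both factors. It contains no pair $(0,x')$ with $x'\neq0$, because $\SH(K_{\hA})$ is a faithful module. As both factors have the same dimension, it is the graph of an isomorphism. This isomorphism comes from a similitude, as in Lemma~\ref{taelman}. Finally, $\sF_A^{\rH}$ is nonzero on $\SH(K_A)$ by multiplicity one, since its image contains $\SH(K_{\hA})$.
\end{proof}

We put $\ta=e^{-\delta/2}\alpha$ and $\tde=e^{-\delta/2}\delta=\delta+m\beta$, and we define two lattices in $\tH(K_A)$:
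\[
\Lambda_0(A)=\Z\ta\oplus\NS(A)\oplus\Z\beta,\qquad \Lambda(A)=\Lambda_0(A)\oplus\Z\tde .
\]
The second sum is orthogonal, and $\Lambda(A)$ spans the rational vectors orthogonal to $\sigma_{K_A}$. Let $\lambda\in\NS(K_A)$ and $\tilde\lambda=e^{-\delta/2}\lambda$. The isometry $e^\lambda$ preserves $\Lambda(A)$. It is the Eichler transvection that fixes $\beta$ and satisfies
\begin{equation}\label{transvection}
e^\lambda\ta=\ta+\tilde\lambda+\tfrac12q(\lambda)\beta .
\end{equation}

\begin{proposition}\label{action}
There is an isometry $\psi_A\colon\tH(K_A)\to\tH(K_{\hA})$ such that $\sF_A^{\rH}(u^n)=m^2(\psi_Au)^n$ for all isotropic $u$. It satisfies
\[
\psi_A(\beta)=\ta,\qquad\psi_A(\ta)=\beta,\qquad\psi_A(\tde)=\pm\tde,\qquad\psi_A(\lambda)=\hat\lambda\quad(\lambda\in\NS(A)),
\]
where $\lambda\mapsto\hat\lambda$ is the isometry $\NS(A)\to\NS(\hA)$ induced by the Fourier transform of $A$. Moreover $v(\sF_A^R\cO_z)=m\,\ta^n$ for every point $z$ of $K_{\hA}$.
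\end{proposition}

\begin{proof}
The two quadratic spaces are isometric and have odd dimension. Taking determinants, we see that the multiplier of a similitude between them is a square. We can thus choose the similitude $\psi_A$ of $\cF_A$ to be an isometry. By \eqref{powers} and \eqref{adjoint}, we have $\sF_A^{\rH}(u^n)=\mu(\psi_Au)^n$ with $\mu^2=m^4$.

If $x\in K_A$ is a reduced subscheme, then $\sF_A\cO_x=\Psi_{\hA}(\Ind M)$ for some $M\in\mathrm{Pic}^0(N_{\hA})$. By \eqref{slope}, the class $\frac{\mu}{m}(\psi_A\beta)^n$ has rank $m!=m\cdot n!$ and slope $-\delta/2$. Hence, after changing the sign of $\psi_A$ if necessary, $\psi_A\beta=\ta$ and $\mu=m^2$. The same computation for $\sF_A^R$ gives $v(\sF^R_A\cO_z)=m\,\ta^n$ and $\psi_A^{-1}\beta=\pm\ta$. The sign is $+$ because $\psi_A$ is an isometry.

Let $L$ be an ample line bundle on $A$, let $\lambda=c_1(L)$, and let $\chi=q(\lambda)/2$. The object $\Psi_A(\Ind L^\boxtimes)$ has Mukai vector $m\,(e^\lambda\ta)^n$. View N\'eron--Severi classes as symmetric homomorphisms. The class of $L^\boxtimes$ is then $\iota\circ\phi_L^{\times m}$. By \cite{Muk}, the slope of the Fourier transform of $L^\boxtimes$ is minus the inverse of this homomorphism. Its pullback by $\iota$ is $-\hat\iota\circ(\phi_L^{-1})^{\times m}$, that is $(\hat\lambda/\chi)^\boxtimes$. By \eqref{slope}, the vector
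\[
\psi_A(e^\lambda\ta)=\beta+\psi_A\lambda+\chi\ta
\]
is proportional to $e^{\hat\lambda/\chi}\ta$. As $\psi_A\lambda$ is orthogonal to $\ta$ and $\beta$, we get $\psi_A\lambda=\hat\lambda$. Since ample classes span $\NS(A)$, this holds for every $\lambda$. Finally, $\psi_A\tde$ is orthogonal to $\Lambda_0(\hA)$ and to $\sigma_{K_{\hA}}$, so it is $\pm\tde$.
\end{proof}

\begin{corollary}\label{norm}
Let $G\in\Db(K_A)$ be an object whose Mukai vector is $\Gamma_A$-invariant. Then $\langle v(G),(e^\lambda\ta)^n\rangle$ is an integer for all $\lambda\in\NS(K_A)$.
\end{corollary}

\begin{proof}
Twisting $G$ by a line bundle, we may assume that $\lambda=0$. Let $C\subset\Gamma_{\hA}$ be a cyclic subgroup of order $m$. Some coset of $C$ in $\hA$ has sum zero, and defines a point $z\in K_{\hA}$ fixed by $C$. We have
\[
\Ind_1^{\Gamma_{\hA}}\cO_z=\bigoplus_{\eta\in C^\vee}\Ind_C^{\Gamma_{\hA}}(\cO_z\otimes\eta).
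\]
The $m$ summands are twists of one another by characters of $\Gamma_{\hA}$. Applying $\widetilde{\sF}_A^{-1}$, we see that $\sF_A^R\cO_z$ is a direct sum of $m$ translates of a single object. Hence $m$ divides $\chi(G,\sF_A^R\cO_z)=m\,\langle v(G),\ta^n\rangle$.
\end{proof}

\subsection{Chains of Fourier transforms}

\subsubsection{The group of a chain}
A \emph{chain of length $k$} is a composition of $k$ Fourier transforms and of any number of tensor products by line bundles. It acts on the classes $u^n$ by $u^n\mapsto m^{2k}(gu)^n$, where $g$ is the product of the corresponding isometries $\psi$ and $e^\lambda$. We call $g$ the isometry of the chain.

\begin{proposition}\label{chain}
Let $\Phi\colon\Db(Y)\to\Db(K_A)$ be an equivalence, and let $\cQ\colon\Db(Y)\to\Db(K_{A'})$ be its composition with a chain of length $k$. Then $\cQ$ is a good kernel for a finite group $H$ acting on $K_{A'}$ through a homomorphism $H\to\Gamma_{A'}$. If $H_0$ is the kernel of this homomorphism, then:
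\begin{enumerate}
\item[(a)] $H_0$ contains a subgroup $\mu_m$, central in $H$, acting on $\cQ$ by scalar multiplication, and $H/\mu_m$ is abelian of order $m^{4k}$;
\item[(b)] every element of $H_0$ that is central in $H$ belongs to $\mu_m$;
\item[(c)] $H\to\Gamma_{A'}$ is surjective if $k\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Admissibility is stable under composition. For the other properties we use induction on the number of factors, starting from $H=\mu_m$.

First compose $\cQ$ with the tensor product by a line bundle $L$. The isomorphism class of $L$ is $\Gamma_{A'}$-invariant. The group $\rH^2(\Gamma_{A'},\C^\times)$ is killed by $m$, so $L$ is equivariant for a central extension $\Theta$ of $\Gamma_{A'}$ by $\mu_m$. We replace $H$ by the quotient of $H\times_{\Gamma_{A'}}\Theta$ by the antidiagonal copy of $\mu_m$. The groups $\Ext^*(\cQ G,\cQ G')$ do not change as representations of $H/\mu_m$, so full faithfulness is preserved. The commutator pairing of $H/\mu_m$ changes by a pairing pulled back from $\Gamma_{A'}$, so (b) is preserved.

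Now compose $\cQ$ with $\sF_{A'}$. The new kernel is equivariant for the quotient $H'$ of $H\times_{\Gamma_{A'}}\mathcal{H}_{A'}$ by the antidiagonal $\mu_m$. We have $H'/\mu_m=H/\mu_m\times\Gamma_{\hA'}$, which gives (a) and (c). Since $\widetilde{\sF}_{A'}$ is an equivalence, the $H/\mu_m$-equivariant map
\[
\Ext^*(\cQ G,\cQ G')\longrightarrow\Ext^*(\sF_{A'}\cQ G,\sF_{A'}\cQ G')^{\Gamma_{\hA'}}
\]
is bijective. Taking invariants gives full faithfulness. To check (b), note that $H'_0/\mu_m=H/\mu_m$, with the same commutator pairing. An element of this group that pairs trivially with $\Gamma_{\hA'}$ has trivial image in $\Gamma_{A'}$. If it also pairs trivially with $H/\mu_m$, it is trivial by the induction hypothesis.
\end{proof}

\begin{lemma}\label{rank}
Keep the notation of Proposition~\ref{chain}, with $k\geq1$. Let $H_1\supset H_0$ be a subgroup of $H$ whose index $\kappa$ is divisible by $m^2$. Let $H_1/H_0$ act on a connected manifold, and let $V$ be an $H_1$-equivariant complex vector bundle on it, on which $\mu_m$ acts by scalar multiplication. Then $m^{2k-1}$ divides $\kappa\,\mathrm{rk}(V)$.
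\end{lemma}

\begin{proof}
Let $Z_0$ be the centre of $H_0$, and put $R=|Z_0/\mu_m|$. Consider the irreducible representations of $H_0$ on which $\mu_m$ acts by scalar multiplication. By the Stone--von Neumann theorem, they are indexed by the $R$ characters of $Z_0$ extending the inclusion $\mu_m\subset\C^\times$. They all have the same dimension $e$, and $e^2R=|H_0/\mu_m|=m^{4k-4}$.

By (b), the commutator map $H\to(Z_0/\mu_m)^\vee$ is surjective. So $H$ permutes these $R$ characters transitively, by translations. The orbits of $H_1$ have a common size $R_1$, and $R$ divides $\kappa R_1$. Isotypic subbundles of $V$ indexed by the same orbit have the same rank, so $eR_1$ divides $\mathrm{rk}(V)$. Therefore $(\kappa\,\mathrm{rk}(V))^2$ is divisible by $\kappa\,e^2(\kappa R_1)$, hence by $m^2e^2R=m^{4k-2}$.
\end{proof}

\subsubsection{Moving isotropic vectors}
Let $w\in\Lambda(A)$ be primitive and isotropic. We write
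\begin{equation}\label{decomposition}
w=d\,w_1+a\,\tde,\qquad d\geq1,\quad w_1\in\Lambda_0(A)\ \text{primitive}.
\end{equation}
Then $\gcd(d,a)=1$ and $d^2q(w_1)=2ma^2$. As $q(w_1)$ is even, $d^2$ divides $m$. We denote by $U$ the hyperbolic plane.

\begin{lemma}\label{move}
Assume that $\NS(A)$ contains a copy of $U$.
\begin{enumerate}
\item[(i)] There is a chain from $K_A$ to itself, of positive length, whose isometry sends $w$ to a vector $f+b\beta$, where $f\in\NS(K_A)$ is primitive and isotropic and $b\in\Z$.
\item[(ii)] If $q(u,w)=1$ for some $u\in\Lambda(A)$, there is a chain whose isometry sends $w$ to $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The isometry $\psi_{\hA}\psi_A$ is the identity on $\Lambda_0(A)$ and $\pm1$ on $\tde$, so its square is the identity on $\Lambda(A)$. The isometries $e^\lambda$ and $\psi_A^{-1}e^{\lambda'}\psi_A$ of $\Lambda(A)$, for $\lambda\in\NS(K_A)$ and $\lambda'\in\NS(K_{\hA})$, are thus all induced by chains of positive length. They are the Eichler transvections based at $\beta$ and at $\ta$, with parameter in $\NS(A)\oplus\Z\tde$. Let $\mathrm{E}$ be the group they generate.

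By Eichler's criterion \cite[Prop.~3.3]{GHS}, $\mathrm{E}$ is transitive on the vectors of divisibility one with a given square. This proves (ii). The transvections with parameter in $U\subset\NS(A)$ fix the orthogonal complement of $\Z\ta\oplus\Z\beta\oplus U$. They suffice to move any vector of $\Z\ta\oplus\Z\beta\oplus U$ into $U$, by \cite[Lemma~3.2]{GHS}. We can thus arrange that $w_1\in\NS(A)$. Then $w=f+am\beta$ with $f=dw_1+a\delta$, which proves (i).
\end{proof}

\section{Proof of the main result}

\subsection{Results on manifolds of generalized Kummer type}

Besides the global Torelli theorem (\cite{Ver2}, \cite[Thm.~1.3]{MarS}), we use the following facts.
\begin{enumerate}
\item[(K1)] Let $g$ be an isometry of $\rH^2(K_A,\Z)$ of determinant one, which acts trivially on the discriminant group and preserves the orientation of the positive $3$-spaces. Then $g$ is a monodromy operator \cite[Thm.~1.4]{MarK}.
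\item[(K2)] Birational projective hyperk\"ahler manifolds of generalized Kummer type are derived equivalent \cite{DWZ}.
\item[(K3)] A manifold of generalized Kummer type carrying a nontrivial nef isotropic line bundle admits a Lagrangian fibration over $\PP^n$ (\cite{Yos}, \cite{Mat}).
\item[(K4)] Let $X\to\PP^n$ be a Lagrangian fibration of a manifold of generalized Kummer type. The automorphisms of $X$ acting trivially on $\rH^2(X,\Z)$ and on the base form a group of order $m^2$. Indeed, by \cite[\S5]{Kim} this group is $(\Z/d_1)^2\oplus(\Z/d_2)^2$, where $(1,\dots,1,d_1,d_2)$ is the polarization type of the fibres, and $d_1d_2=m$ by \cite{Wie}.
\end{enumerate}

Let $X$ and $Y$ be as in the theorem. By \cite{HNW}, the variety $Y$ is hyperk\"ahler of dimension $2n$. By Orlov's theorem, the equivalence $\Phi\colon\Db(Y)\to\Db(X)$ is given by a kernel. We denote its similitude by $\varphi$. We are free to replace $Y$ by a deformation.

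\subsection{Reduction to a special generalized Kummer variety}

\begin{lemma}\label{density}
Let $M_1$ be a primitive sublattice of rank at least $3$ of a lattice $M$, and let $v\in M\smallsetminus M_1$ be primitive. Consider the rank two sublattices $T\subset M_1$ such that $\Z v\oplus T$ is primitive in $M$. The planes $T_\R$ are dense in the Grassmannian of planes of $M_1\otimes\R$.
\end{lemma}

\begin{proof}
Write $M=M_1\oplus M_2$ as abelian groups. Then $v=v_1+cv_2$, with $v_1\in M_1$, $v_2\in M_2$ primitive, and $c\geq1$. Choose a basis $(b_i)$ of $M_1$ such that $v_1\in\Z b_1$. Let $g\in\mathrm{SL}(M_1)$ be congruent to the identity modulo $c$. The vectors $v$, $gb_2$, $gb_3$ are independent modulo every prime, so $T=\Z gb_2\oplus\Z gb_3$ has the required property. It remains to recall that a lattice of $\mathrm{SL}(M_1\otimes\R)$ acts on the Grassmannian with dense orbits \cite[Lemma~8.5]{Mos}.
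\end{proof}

When $X=K_A$, we denote by $w$ a generator of $\Q\varphi(\beta_Y)\cap\Lambda(A)$, and we decompose it as in \eqref{decomposition}.

\begin{proposition}\label{reduction}
To prove the theorem, we may assume that $X=K_A$, that $\NS(A)$ contains $U$, and that $q(u,w_1)=1$ for some $u\in\Lambda_0(A)$.
\end{proposition}

\begin{proof}
We use Nikulin's theorem \cite[Chap.~14, \S1]{HuyK3} in the following form: an even positive definite lattice of rank $r$ embeds primitively in $U^{r}$, and its primitive embedding in $U^{r+1}$ is unique up to isometry.

\smallskip
\textbf{Step 1.} By parallel transport, identify $\rH^2(X,\Z)$ with $\rH^2(K_{A_0},\Z)$ for some abelian surface $A_0$. View this lattice as $v^\perp\subset M=U_1\oplus\rH^2(A_0,\Z)$, where $U_1\simeq U$ and $v\in U_1$ is primitive with $q(v)=2m$. Write $\rH^2(A_0,\Z)=U_2\oplus U_3\oplus U_4$.

Let $M_1\subset\rH^2(X,\Z)$ be the sublattice orthogonal to $\varphi(\alpha_Y)$ and $\varphi(\beta_Y)$. Its rank is at least $5$, and $\sigma_X\in M_1\otimes\C$. Choose $T$ as in Lemma~\ref{density}, with $T_\R$ close to the plane spanned by the real and imaginary parts of $\sigma_X$. The isotropic line $t\subset T_\C$ close to $\C\sigma_X$ belongs to $\Omega$, and $B_t=0$. By Proposition~\ref{special}, we may replace $(X,Y)$ by $(X_t,Y_t)$.

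By Nikulin's theorem applied to $\Z v\oplus T$, there is an isometry $g$ of $M$ that fixes $v$ and sends $T$ into $U_2\oplus U_3$. After composing $g$ with an isometry of $U_4$, its restriction to $v^\perp$ satisfies the hypotheses of (K1). The period map of two-dimensional complex tori is surjective, so $g(t)$ is the period of a marked deformation $A$ of $A_0$. This torus has Picard number $4$, hence is an abelian surface. By the global Torelli theorem, $X$ is birational to $K_A$. By (K2), we may assume that $X=K_A$.

\smallskip
\textbf{Step 2.} We now take the unimodular lattice $M=\Z\ta\oplus\rH^2(A,\Z)\oplus\Z\beta$ and the vector $v=w_1$. Let $M_1\subset\rH^2(A,\Z)$ be the sublattice orthogonal to $\varphi(\alpha_Y)$ and $\varphi(\beta_Y)$. Its rank is at least $4$. If $w_1$ belonged to $M_1$, we would get $q(w_1)=0$, hence $w=w_1$, and $w$ would be orthogonal to $\varphi(\alpha_Y)$. This is impossible, so Lemma~\ref{density} applies.

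As in Step 1, we may replace $A$ by a small deformation whose transcendental lattice $T$ is such that $\Z w_1\oplus T$ is primitive in $M$. The vector $w$ does not change. Since $M$ is unimodular, there is a vector $u\in T^\perp=\Lambda_0(A)$ with $q(u,w_1)=1$. Finally, Nikulin's theorem applied to $T\subset U^3$ shows that $\NS(A)$ contains $U$.
\end{proof}

\subsection{The class of a point}

Let $\Phi\colon\Db(Y)\to\Db(K_A)$ be an equivalence. We define a nonzero rational number $\nu$ by
\[
\Phi^{\rH}(\pt)=\frac{\nu}{m}\,w^n .
\]
For instance, $\nu=1$ if $\Phi$ is the identity and $w=\beta$.

\begin{proposition}\label{integer}
If $\NS(A)$ contains $U$, then $\nu$ is an integer.
\end{proposition}

\begin{proof}
Let $\cQ$ be the composition of $\Phi$ with a chain of length $k\geq1$ as in Lemma~\ref{move}~(i), and let $H$ be the group given by Proposition~\ref{chain}. Then
\begin{equation}\label{leading}
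\cQ^{\rH}(\pt)=\nu\,m^{2k-1}(f+b\beta)^n=\nu\,m^{2k-1}f^n+(\text{terms of degree}>2n).
\end{equation}
The set $\Omega$ attached to $\cQ$ consists of the nearby lines $\C(\sigma_t+s\beta)$ such that $q(\sigma_t,f)=0$. Choose $\sigma_t$ such that the deformation $X_t$ of $K_A$ has $\NS(X_t)=\Z f$. All curve classes on $X_t$ are proportional to the isotropic class $f$, so the K\"ahler cone is the positive cone \cite{Bou}. Hence $f$ or $-f$ is nef, and (K3) gives a Lagrangian fibration $\pi\colon X_t\to\PP^n$. Since $c_1(\pi^*\cO(1))\in\Z f$, the class of a smooth fibre is an integer multiple of $f^n$. The group $\Gamma_A$ acts on $X_t$ and on the base of $\pi$. By (K4), its image in $\mathrm{Aut}(\PP^n)$ has order $\kappa$ divisible by $m^2$.

Now choose $s$ outside a countable set, and consider the complex $\cQ_t$ of Proposition~\ref{deform}. By Lemma~\ref{isotropic}~(ii), the support of each $\cQ_{t,y}$ has finite image in $\PP^n$. By Lemma~\ref{connected}, this image is a single $\Gamma_A$-orbit. The support of $\cQ_t$ surjects onto $X_t$, so we can choose $y$ such that this orbit consists of $\kappa$ regular values of $\pi$.

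Let $X_1,\dots,X_\kappa$ be the corresponding fibres, and let $H_1\subset H$ be the stabilizer of $X_1$. It has index $\kappa$ and contains $H_0$. By excision and the equivariant Thom isomorphism, $\cQ_{t,y}$ defines a class in
\[
\mathrm{K}_H\Bigl(X_t,\ X_t\smallsetminus\bigcup_iX_i\Bigr)\simeq\mathrm{K}_{H_1}(X_1).
\]
This class is a difference of equivariant bundles on which $\mu_m$ acts by scalar multiplication. If $\rho$ is its rank, Lemma~\ref{rank} shows that $m^{2k-1}$ divides $\kappa\rho$. On the other hand,
\[
\cQ^{\rH}(\pt)=\ch(\cQ_{t,y})\sqrt{\td}=\kappa\rho\,[X_1]+(\text{terms of degree}>2n).
\]
Comparing with \eqref{leading} and using $f^n\neq0$, we get $\nu\in\Z$.
\end{proof}

\subsection{The divisibility}

\begin{proposition}\label{done}
If $\NS(A)$ contains $U$, then $d=1$ for every equivalence $\Phi\colon\Db(Y)\to\Db(K_A)$.
\end{proposition}

\begin{proof}
Put $G=\Phi(\cO_Y)$. Let $\ell$ be the linear form on $\tH(K_A)$ proportional to $u\mapsto q(\alpha_Y+r_Y\beta_Y,\varphi^{-1}u)$ and normalized by $\ell(w)=1$. The map $\Phi^{\rH}$ preserves the Mukai pairing, and $\chi(\cO_Y,\cO_y)=1$. Hence \eqref{todd} gives
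\begin{equation}\label{linear}
\langle v(G),u^n\rangle=\frac{m}{\nu}\,\ell(u)^n\qquad\text{for all isotropic } u .
\end{equation}
Suppose that a prime $p$ divides $d$, and let $e$ be the $p$-adic valuation of $m$. As $d^2$ divides $m$, we have $e\geq2$, and therefore $n\geq p^e-1>e$.

\smallskip
\textbf{Step 1: $\ell$ is $p$-integral on $\Lambda(A)$, and $\ell(\tde)$ is a $p$-adic unit.}
By Corollary~\ref{invariant}, the class $v(G)$ is $\Gamma_A$-invariant. By Corollary~\ref{norm} and \eqref{linear}, the number $\frac m\nu\,\ell(e^\lambda\ta)^n$ is an integer for all $\lambda\in\NS(K_A)$. Proposition~\ref{integer} shows that the valuation of $m/\nu$ is at most $e$, which is less than $n$. Hence $\ell(e^\lambda\ta)$ is $p$-integral. Since $U\subset\NS(A)$, formula \eqref{transvection} shows that the vectors $e^\lambda\ta$ generate $\Lambda(A)$. This proves the first assertion. The second one follows from $1=\ell(w)=d\,\ell(w_1)+a\,\ell(\tde)$.

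\smallskip
\textbf{Step 2: $p$ divides $\ell(\beta)$.}
The vectors $u_\varepsilon=\beta+\varepsilon\delta-m\varepsilon^2\alpha$ are isotropic. The derivative of $u_\varepsilon^n$ at $\varepsilon=0$ is the class $n\beta^{n-1}\delta\in\rH^{4n-2}(K_A,\Q)$. Its cup product with a class $x\in\rH^2$ is $n\,q(x,\delta)\beta^n=nm\,q(x,\delta)\,\pt$. Differentiating \eqref{linear} thus gives
\[
\ell(\beta)^{n-1}\ell(\delta)=-\nu\,q(c_1(G),\delta)\in2m\Z .
\]
By Step 1, $\ell(\delta)=\ell(\tde)-m\,\ell(\beta)$ is a $p$-adic unit. Hence $p$ divides $\ell(\beta)$.

\smallskip
\textbf{Step 3: contradiction.}
The line bundle $\cO(\delta)$ on $K_{\hA}$ is $\Gamma_{\hA}$-linearized, so
\[
\mathsf{R}=\widetilde{\sF}_A^{-1}\circ(-\otimes\cO(\delta))\circ\widetilde{\sF}_A
\]
is an autoequivalence of $\Db(K_A)$. Its similitude is the isometry $g=\psi_A^{-1}e^\delta\psi_A$, which preserves $\Lambda(A)$. By Proposition~\ref{action},
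\[
g(\tde)=\tde\mp2m\ta,\qquad g^{-1}(\beta)=\beta\mp\tde-m\ta .
\]
The vector attached to the equivalence $\mathsf{R}\Phi$ is $gw$, and the linear form attached to it is $\ell\circ g^{-1}$. The vector $gw$ lies in $p\Lambda(A)+\Z\tde$, so its integer $d$ is again divisible by $p$. Step 2, applied to $\mathsf{R}\Phi$, says that $p$ divides
\[
\ell(g^{-1}\beta)=\ell(\beta)\mp\ell(\tde)-m\,\ell(\ta).
\]
But this number is a $p$-adic unit, by Steps 1 and 2 applied to $\Phi$.
\end{proof}

\subsection{End of the proof}

We are in the situation of Proposition~\ref{reduction}. By Proposition~\ref{done}, we have $w=w_1+a\tde$, so $q(u,w)=q(u,w_1)=1$. By Lemma~\ref{move}~(ii), there is a chain whose isometry sends $w$ to $\beta$. By Proposition~\ref{chain}, its composition with $\Phi$ is a good kernel. The similitude of this kernel sends $\beta_Y$ into $\Q\beta$. By Proposition~\ref{graph}, $Y$ is deformation equivalent to $K_A$. \qed

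\section{Conclusion and perspectives}

\subsection{The generalized Kummer case}
A smooth projective variety with the derived category of a manifold of generalized Kummer type has the same deformation type. Statements about equivalences between two such manifolds therefore apply as soon as one of the two varieties is of this type. The smoothness and the simple connectedness of the partner enter through Proposition~\ref{graph}. The equivalence $\widetilde{\sF}_A$ shows that the conclusion fails for orbifolds.

\subsection{Beyond the generalized Kummer case}
We do not settle the question for an arbitrary hyperk\"ahler manifold. Propositions~\ref{deform} and~\ref{graph} hold for every deformation type. What is missing in general is a supply of kernels like the chains of \S4: they need not be invertible, but they must preserve good kernels and move enough isotropic vectors.

\appendix
\section{Proof of the semiregularity theorem}\label{appendix}

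We prove Theorem~\ref{semireg}. We first solve the equation for $D_t$ up to a finite-dimensional obstruction, following Kuranishi. We then show that the obstruction vanishes, using Quillen's Chern--Weil theory of superconnections \cite{Qui}. All metrics and connections are chosen $H$-invariant.

\subsection{The Kuranishi equation}

Let $E$ be the graded smooth bundle underlying $\cQ$, and let $\mathsf{d}$ be its differential. Choose a degree-preserving connection $\nabla$ with $\nabla^{0,1}=\bar\partial_E$. Let $\nabla=\nabla_t^{1,0}+\nabla_t^{0,1}$ be its decomposition on $Z_t$. For small $t$, the projection $\mathrm{T}^{0,1}Z_t\to\mathrm{T}^{0,1}Z$ is an isomorphism. We use it to identify $A^{0,*}(Z_t,\End E)$ with $L=A^{0,*}(Z,\End E)$, graded by total degree. The first order operators $\mathfrak{d}_t=[\mathsf{d}+\nabla^{0,1}_t,-]$ on $L$ depend smoothly on $t$. For $a\in L^1$, put
\[
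o(t,a)=(\mathsf{d}+\nabla^{0,1}_t+a)^2+2\pi i\,B_t^{0,2}=o(t,0)+\mathfrak{d}_ta+a^2\ \in L^2 .
\]
We have $o(0,0)=0$. The complex $(L,\mathfrak{d}_0)$ is elliptic and computes $\Ext^*(\cQ,\cQ)$. Let $\Pi$ be its harmonic projector, $\mathsf{G}$ its Green operator, and $h=\mathfrak{d}_0^*\mathsf{G}$. Then $1=\Pi+\mathfrak{d}_0h+h\mathfrak{d}_0$, and $h$ gains one derivative.

Fix a Sobolev norm $\|\cdot\|$ of large order. For small $t$, the contraction principle gives a unique small solution $a_t$ of
\[
a=-h\bigl(o(t,0)+(\mathfrak{d}_t-\mathfrak{d}_0)a+a^2\bigr),
\]
and $\|a_t\|=O(|t|)$. By uniqueness, $a_t$ is $H$-invariant, and it tends to zero in every Sobolev norm. Applying the Laplacian to the equation gives a semilinear second order equation with smooth coefficients, which is elliptic for small $t$. Hence $a_t$ is smooth.

Put $D_t=\mathsf{d}+\nabla^{0,1}_t+a_t$ and $o_t=o(t,a_t)$. We must prove that $o_t=0$. As $a_t$ lies in the image of $h$, we have $h\mathfrak{d}_0a_t=a_t$, so the equation reads $h\,o_t=0$. As $B_t$ is closed, the Bianchi identity gives $\mathfrak{d}_to_t+[a_t,o_t]=0$. Therefore
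\begin{equation}\label{estimate}
\|o_t-\Pi o_t\|=\bigl\|h\bigl((\mathfrak{d}_0-\mathfrak{d}_t)o_t-[a_t,o_t]\bigr)\bigr\|=O(|t|)\,\|o_t\| .
\end{equation}

\subsection{Vanishing of the obstruction}

Consider the superconnection $\mathbb{A}_t=D_t+\nabla_t^{1,0}$ on $E$. Put $\mathcal{R}_t=\mathbb{A}_t^2+2\pi i\,B_t$ and $c=i/2\pi$. By \cite{Qui}, the form $\Theta_t=\str\exp(c\,\mathcal{R}_t)$ is closed and represents $\ch(\cQ)\,e^{-B_t}$.

Give the weight $j-i+k$ to a form of type $(i,j)$ on $Z_t$ with values in the endomorphisms of degree $k$ of $E$. The operator $D_t$ has weight $1$ and $\nabla_t^{1,0}$ has weight $-1$. Hence
\[
\mathcal{R}_t=o_t+\mathcal{R}_t'+\mathcal{R}''_t ,
\]
where the three terms have weights $2$, $0$ and $-2$. The form $\mathcal{R}'_0=[D_0,\nabla_0^{1,0}]$ represents the Atiyah class of $\cQ$, up to sign. The supertrace vanishes on endomorphisms of nonzero degree. Therefore the sum of the components of $\Theta_t$ of type $(i,i+2)$ is
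\[
c\,\str\bigl(o_t\exp(c\,\mathcal{R}_t')\bigr)+O(\|o_t\|^2).
\]

Let $\eta$ be a harmonic form of type $(j+2,j)$ on $Z$. By the stability theorem of Kodaira and Spencer, $\eta$ extends to a continuous family $\eta_t$ of closed forms of type $(j+2,j)$ on the K\"ahler manifolds $Z_t$. If $t$ satisfies \eqref{hodge}, then $\int_Z\Theta_t\wedge\eta_t=0$. As $t\to0$, we have $\mathcal{R}_t'\to\mathcal{R}_0'$ and $\|o_t\|\to0$. Together with \eqref{estimate}, this gives
\[
\Bigl|\int_Z\str\bigl(\Pi o_t\cdot\exp(c\,\mathcal{R}'_0)\bigr)\wedge\eta\,\Bigr|\leq\epsilon(t)\,\|o_t\|,
\]
where $\epsilon(t)\to0$. Let $\eta$ run through a basis of harmonic forms of the types $(j+2,j)$. Up to nonzero constants, the integrals on the left are then the coordinates of $\mathrm{sr}(\Pi o_t)$. The map $\mathrm{sr}$ is injective on the finite-dimensional space of invariant harmonic elements of $L^2$. Hence $\|\Pi o_t\|\leq\epsilon'(t)\|o_t\|$, with $\epsilon'(t)\to0$. By \eqref{estimate}, we conclude that $o_t=0$ for every small $t$ satisfying \eqref{hodge}. \qed

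\end{document}
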